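\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=red]{hyperref}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dl}{d\log}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regularity of weak K\"ahler-Einstein metrics\\ on klt pairs in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Weak K\"ahler-Einstein metrics on a klt pair $(X,D)$ are obtained by solving a degenerate Monge-Amp\`ere equation (\cite{EGZ}, \cite{BBEGZ}). They are smooth on $X^{\rm reg}\setminus\Supp D$, but the construction says little about the metric near the remaining points. For $D=0$, Tian conjectured that they are orbifold metrics outside complex codimension three. Li and Tian \cite{LT} proved this for $\mathbb Q$-Fano varieties by means of an orbifold resolution due to Xu, and they asked for a purely differential geometric proof.

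Guenancia and P\u aun \cite{GP24} gave a second proof for projective varieties, using Artin approximation. Guenancia, Pan and P\u aun \cite{GPP} deduced from the projective case the same result for compact K\"ahler spaces that have a locally trivial algebraic approximation, and in particular for Calabi-Yau spaces. Koll\'ar and Ou \cite{KO} constructed analytic orbifold resolutions that preserve the locally trivial part of the orbifold locus, and Hallgren and Zhang \cite{HZ} proved orbifold regularity for singular K\"ahler-Ricci shrinkers. At general klt points the metric space is now known to be RCD \cite{GSS}. Asymptotics are known at certain singularities modelled on Calabi-Yau cones (\cite{HS}, \cite{CS}, \cite{Zh}).

When $D\neq0$, orbifold charts no longer describe the pair in codimension two, because a transversal slice of $D$ can be any plane curve singularity. The normal crossing case is treated in \cite{GP16}. On surfaces, de Borbon and Spotti \cite{dBS} determined the Calabi-Yau metric when all singular points are isomorphic to stable cones, and proposed a conjectural picture for general curves. De Borbon and Edwards \cite{dBE} constructed local Calabi-Yau metrics for unstable configurations of lines and for unstable cusps. The strictly semistable case is discussed in \cite{dBS2}; we know of no earlier description of the metric there.

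In this paper we first show that orbifold regularity is a local fact, with a necessary and sufficient condition. We then determine the metric, up to uniform equivalence, in codimension two on every klt pair. Weak K\"ahler-Einstein metrics are understood as in Definition \ref{def}, which is local and allows a smooth twisting form.

\begin{thm}\label{orb}
Let $\omega$ be a weak K\"ahler-Einstein metric defined near an orbifold point $p$ of a klt pair $(X,D)$. Then $\omega$ is a smooth orbifold metric near $p$ if and only if it is strictly positive at $p$.
\end{thm}

\begin{thm}\label{main}
Let $(X,D)$ be a compact klt pair. There is an analytic subset $Z\subset X$ of codimension at least three with the following property. Near every $p\in X\setminus Z$ there is an explicit Hermitian metric $h$ on $X^{\rm reg}\setminus \Supp D$ such that every weak K\"ahler-Einstein metric $\omega$ defined near $p$ and strictly positive at $p$ satisfies
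\[
C^{-1}h\le\omega\le Ch
\]
near $p$, for some $C>0$. If $p\notin\Supp D$, then $h$ is the flat orbifold metric. Otherwise $h$ is given by formula \eqref{model} below, in terms of the Puiseux expansions of $D$.
\end{thm}

On compact K\"ahler spaces strict positivity always holds, by a theorem of Chen, Chiu, Hallgren, Sz\'ekelyhidi, T\^o and Tong \cite{CCHSTT}. This gives the following.

\begin{cor}\label{global}
Let $(X,D)$ be a compact K\"ahler klt pair, and let $\omega$ be a weak K\"ahler-Einstein metric in a K\"ahler class. Then $\omega$ is a smooth orbifold metric on the whole orbifold locus of $(X,D)$. It is uniformly equivalent to the model $h$ near every point of $X\setminus Z$, and hence near every point if $X$ is a surface.
\end{cor}

For $D=0$, the corollary removes the approximation hypothesis from \cite[Theorem A]{GPP}. For $D\ne0$, it assumes neither stability nor homogeneity of the singularities. In the strictly semistable case the model contains a logarithmic factor. For example, if $D=\frac16\{y^2=x^3\}$ near $0\in\C^2$, then along the $x$-axis $|\partial_x|^2_\omega$ is comparable to $(-\log|x|)^{1/2}$. We prove uniform equivalence only. In the cases that it covers, \cite{dBS} also gives a rate of convergence to the cone.

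The proof of Theorem \ref{orb} uses no resolution and no approximation of $X$. Together with \cite{CCHSTT}, it gives the proof without orbifold resolutions asked for in \cite{LT}. The idea of using strict positivity to obtain cutoff functions for a mean value inequality comes from \cite{GPP}, where orbifold regularity is assumed and then made quantitative. We apply the inequality to second differences of the potential, as in \cite{BT} and \cite{BD}, and these are bounded a priori. For Theorem \ref{main} we compare $\omega$ with a family of almost flat Hermitian metrics, which are constructed in the last section.

\section{Local regularity at orbifold points}

Let $X$ be a normal complex space of dimension $n\geq2$, and let $D$ be an effective $\mathbb Q$-divisor such that $(X,D)$ is klt. Smooth functions and K\"ahler forms $\omega_X$ on $X$ are defined by local embeddings. An adapted volume form is locally of the form $\Omega=e^H|\sigma\wedge\bar\sigma|^{1/m}$, where $\sigma$ generates $\mathcal O(m(K_X+D))$ and $H$ is smooth.

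\begin{defn}\label{def}
A weak K\"ahler-Einstein metric is a K\"ahler form $\omega$ on $X^{\rm reg}\setminus\Supp D$ such that near each point of $X$
\[
\omega=\ddb u,\qquad \omega^n=e^{-\lambda u}\Omega,
\]
where $u$ is bounded and plurisubharmonic (psh), $\lambda\in\mathbb R$, and $\Omega$ is adapted. It is strictly positive at $p$ if $\omega\ge c\,\omega_X$ near $p$ for some $c>0$.
\end{defn}

The untwisted equation is the case where $H$ is pluriharmonic. Suppose that $X$ is compact and $\omega=\omega_X+\ddb\phi$, with $\phi$ bounded and smooth off a divisor. By \cite[Theorem 1.2]{CCHSTT}, $\omega\ge c\,\omega_X$ provided that $\omega^n/\omega_X^n$ lies in $L^{p_0}$ for some $p_0>1$, its logarithm is integrable, and ${\rm Ric}(\omega)\ge-C(\omega+\omega_X)$ as currents on $X^{\rm reg}$. These conditions hold for weak K\"ahler-Einstein metrics. So Corollary \ref{global} follows from Theorems \ref{orb} and \ref{main}.

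A \emph{chart} is a quotient map $\pi:U\to U/\Gamma\subset X$, where $U$ is a ball about $0\in\C^n$ and $\Gamma\subset U(n)$ is finite. We call $\pi(0)$ an \emph{orbifold point} of $(X,D)$ if the chart can be chosen with $K_U=\pi^*(K_X+D)$. Write $\omega_E$ for Euclidean metrics, and regard $\pi$ as a map to some $\C^N$ with $\pi^{-1}(0)=\{0\}$. In any small chart, a strictly positive weak K\"ahler-Einstein metric becomes a K\"ahler form off a hypersurface $S=\{F=0\}$, where $|F|<1$, and it satisfies
\begin{equation}\label{MA}
\omega=\ddb u,\qquad \omega^n=e^{-\lambda u+H}\mu\,dV,\qquad \omega\ge c\,\pi^*\omega_E .
\end{equation}
Here $u$ is bounded, $H$ is smooth, and $\mu=\prod|F_j|^{-2a_j}\in L^{p_0}$ for some $p_0>1$, where the $F_j$ are factors of $F$. At an orbifold point $\mu=1$.

We put $\Delta=\tr_\omega\ddb$. Gradients and integrals refer to $\omega$ unless we say otherwise, and subsolutions are assumed to lie in $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}(U\setminus S)$. For a $(1,0)$-form $\theta$ we write $|\theta|^2$ for the Hermitian form $\sqrt{-1}\theta\wedge\bar\theta$. The symbols $\lesssim$ and $\approx$ denote inequalities up to uniform constants. We shrink $U$ freely.

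The first lemma is a local version of the Sobolev inequality of Guo, Phong, Song and Sturm \cite{GPSS}. Like theirs, it is proved with an auxiliary Monge-Amp\`ere equation.

\begin{lem}\label{sob}
Let $\omega$ be K\"ahler on an open subset $O$ of a ball $B\subset\C^n$, and let $\phi$ be Lipschitz with compact support in $O$.

{\rm (a)} If $v$ is psh near $\Supp\phi$ and has oscillation at most $M$ there, then $\int\phi^2\Delta v\le2M\int|\nabla\phi|^2$.

{\rm (b)} Suppose that $\omega^n=g\,dV$ with $g\in L^{p_0}(dV)$, and put $q_0=n(1+p_0)$. Then $\|\phi\|^2_{2q_0/(q_0-1)}\le C\int|\nabla\phi|^2$, where $C$ depends only on $B$, $p_0$ and $\|g\|_{L^{p_0}(dV)}$.
\end{lem}

\begin{proof}
(a) After mollifying we may assume that $v$ is smooth. The function $\tilde v=2M+\inf v-v$ takes values in $[M,2M]$, and
\[
\int\frac{\phi^2}{\tilde v}\Delta v=\int\Big\langle\nabla\frac{\phi^2}{\tilde v},\nabla\tilde v\Big\rangle\le\int|\nabla\phi|^2 .
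\]

(b) Let $0\le W\in C_c(O)$ and $p'=(1+p_0)/2$. The Cauchy-Schwarz inequality gives $\|W^ng\|_{L^{p'}(dV)}\le C\|W\|_{q_0}^n$. Choose a smooth positive function $\tilde g\ge W^ng$ on $\bar B$ with the same bound. By \cite{CKNS} there is a smooth psh solution of $(\ddb v)^n=\tilde g\,dV$ with $v|_{\partial B}=0$, and Ko\l odziej's estimate \cite{Kol} gives $\|v\|_\infty\le C\|W\|_{q_0}$. The arithmetic-geometric mean inequality gives $\Delta v\ge nW$. By (a), $\int\phi^2W\le C\|W\|_{q_0}\int|\nabla\phi|^2$, and (b) follows by duality.
\end{proof}

Now assume \eqref{MA}. Smooth functions of $|\pi|^2$ provide cutoff functions $\chi$ at $0$ with $|\nabla\chi|+|\Delta\chi|\le C$.

To cut off $S$, let $\psi=\log|F|^2$ and $\eta_T=\eta(-\psi/T)$, where $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Let $\psi_T=T\tilde\eta(\psi/T)$, where $\tilde\eta$ is smooth and convex, equal to the identity near $0$, constant on $(-\infty,-3]$, and has $\tilde\eta''>0$ on $[-2,-1]$. Since $\psi$ is pluriharmonic off $S$,
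\begin{equation}\label{cut}
(|\Delta\eta_T|+|\nabla\eta_T|^2)\,\omega^n\le \frac CT\,\nu_T,\qquad \nu_T=\ddb\psi_T\wedge(\ddb u)^{n-1}.
\end{equation}
The psh functions $\psi_T$ decrease to $\psi$ as $T\to\infty$. As $u$ is bounded, $\nu_T$ converges weakly to a multiple $\nu$ of $[F=0]\wedge(\ddb u)^{n-1}$. This is the Monge-Amp\`ere measure of a bounded function on $S$, so it puts no mass on analytic sets of codimension two in $U$ (see \cite[Ch.~III, \S\S3--4]{Dem}).

In particular $\int|\nabla\eta_T|^2\to0$ on compact sets. Hence Lemma \ref{sob} and Moser iteration apply across $S$ to bounded subsolutions, with the following result. Let $0\le\chi\le1$ have compact support in $U$ and satisfy $|\nabla\chi|\le E$, where $E\ge1$. If $f\ge0$ is bounded and $\Delta f\ge-Vf$ on $\{\chi>0\}\setminus S$, then
\begin{equation}\label{moser}
\sup_{\{\chi=1\}}f\le CE^C\int_{\{\chi>0\}}f .
\end{equation}
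Here $C$ depends only on the data in Lemma \ref{sob}(b) and on $\|V\|_{2q_0}$.

\begin{lem}\label{vf}
Assume \eqref{MA}. If a holomorphic vector field $\xi$ is tangent to every $\{F_j=0\}$, then $|\xi|_\omega$ is bounded near $0$.
\end{lem}

\begin{proof}
Let $\sigma_t$ be the flow of $\xi$ for small $t\in\C$. By tangency, $\sigma_t^*(\mu\,dV)=j_t\,\mu\,dV$, where $j_t$ is positive and smooth in all variables, and $j_0=1$. Put
\[
v_\eps=\frac1{2\pi}\int_0^{2\pi}u\circ\sigma_{\eps e^{i\vartheta}}\,d\vartheta-u .
\]
This function is bounded, and it is nonnegative because $u$ is psh. For K\"ahler forms one has $\tr_\omega\omega'-n\ge\log(\omega'^n/\omega^n)$. Since $\Delta(u\circ\sigma_t)$ is a positive measure, we get
\[
\Delta(u\circ\sigma_t-u)\ge-\lambda(u\circ\sigma_t-u)+(H\circ\sigma_t-H)+\log j_t
\]
in the sense of distributions on $U\setminus S$. Averaging over $|t|=\eps$ gives $\Delta v_\eps\ge-\lambda v_\eps-C\eps^2$. So $f=1+\eps^{-2}v_\eps$ satisfies $\Delta f\ge-Cf$, with $C$ independent of $\eps$.

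For a smooth cutoff function $\chi$, a change of variables gives
\[
\int\chi\,(u\circ\sigma_t-u)\,\mu\,dV=\int u\,\big((\chi\circ\sigma_{-t})j_{-t}-\chi\big)\,\mu\,dV .
\]
The average of the right side over $|t|=\eps$ is $O(\eps^2)$. Thus $f$ is locally bounded in $L^1$, uniformly in $\eps$, and \eqref{moser} gives $v_\eps\le C\eps^2$ near $0$. Finally, $\eps^{-2}v_\eps\to|\xi|^2_\omega$ on $U\setminus S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orb}]
A smooth orbifold metric is clearly strictly positive. Conversely, assume \eqref{MA} with $\mu=1$. Lemma \ref{vf}, applied to the coordinate vector fields, gives $\omega\le C\omega_E$ off $S$. Since $u$ is bounded, $\ddb u$ has no mass on $S$. So the Euclidean Laplacian of $u$ is bounded, and the right side of the Monge-Amp\`ere equation is positive and H\"older continuous. Under these two conditions $u$ is of class $C^{2,\alpha}$, by \cite[Theorem 1.1]{Wang}. Schauder theory then shows that $u$ is smooth and strictly psh.
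\end{proof}

Neither strict positivity nor boundedness of the potential can be omitted. The bounded function $(|z_1|^2+|z_2|^2)^{2/3}(1+|z_3|^2)^{2/3}$, an example of Pogorelov type, has constant Monge-Amp\`ere density. It defines a Ricci-flat metric on the regular part of $(\C^2/\pm1)\times\C$ that is not an orbifold metric. The Eguchi-Hanson metric on $(\C^2\setminus0)/\pm1$ is Ricci-flat and strictly positive, but its potential is unbounded.

In the next section we also need a maximum principle for unbounded subsolutions.

\begin{lem}\label{max}
Assume \eqref{MA}. Let $\Delta f\ge-V$ on $U\setminus S$, where $0\le V\in L^{2q_0}(\omega^n)$. Suppose that $f\le C(1-\log|F|)$, and that $f$ is bounded above near every point of $U$ outside an analytic set $Y$ of codimension at least two. Then $f$ is bounded above near $0$.
\end{lem}

\begin{proof}
Replace $f$ by $\max(f,1)$. Then $f$ lies locally in $L^s(\omega^n)$ for every $s<\infty$. On the support of $\eta_T$ we have $f\le CT$. Let $K\subset U$ be compact, and let $K'$ be a compact neighborhood of $K\cap Y$. Since $f$ is bounded on $K\setminus K'$, \eqref{cut} gives
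\[
\limsup_{T\to\infty}\int_Kf|\Delta\eta_T|\le C\nu(K'),
\]
with $C$ independent of $K'$. As $\nu(Y)=0$, the limit is zero.

Fix $s\ge2$. Let $\Phi_M$ be the $C^1$ function that equals $t^s$ for $t\le M$ and is affine for $t\ge M$. Then $\Phi_M(f)\le C_Mf$ and
\[
\Delta\Phi_M(f)\ge\Phi_M''(f)|\nabla f|^2-\Phi_M'(f)V.
\]
Test this inequality against $\chi^2\eta_T$, and move both derivatives onto the test function. The terms with derivatives of $\eta_T$ tend to zero as $T\to\infty$. Letting $M\to\infty$ afterwards, we obtain
\[
s(s-1)\int\chi^2f^{s-2}|\nabla f|^2\le\int f^s|\Delta\chi^2|+s\int\chi^2f^{s}V<\infty .
\]
So $\chi f^{s/2}$ has finite energy. By truncation and \eqref{cut}, it satisfies the Sobolev inequality of Lemma \ref{sob}. Moser iteration of the last display now bounds $f$.
\end{proof}

\begin{lem}\label{lift}
Let $\omega$ be a strictly positive weak K\"ahler-Einstein metric, pulled back to a chart that is unramified in codimension one. Then $\omega\ge c\,\omega_E$ near $0$. Near any point where $\pi^*D=a\{z_1=0\}$ for a coordinate $z_1$, we also have $\omega\ge c|z_1|^{-2a}|dz_1|^2$.
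\end{lem}

\begin{proof}
We have ${\rm Ric}(\omega)=\lambda\omega-\ddb H\ge-C\omega$, because $\ddb H$ is pulled back from $X$. By the Chern-Lu inequality, $f=\log\tr_\omega\omega_E$ satisfies $\Delta f\ge-C$. By \eqref{MA}, $f$ is locally bounded above wherever $\pi$ is an immersion, and so outside codimension two. If we multiply $F$ by a nonzero $n\times n$ minor of $d\pi$, then also $f\le C(1-\log|F|)$. Lemma \ref{max} gives the first assertion.

For the second, apply Lemma \ref{vf} at the given point, with the identity in place of $\pi$. It shows that $\partial_2,\dots,\partial_n$ have bounded length. Cramer's rule and \eqref{MA} then give $\tr_\omega|dz_1|^2\le C|z_1|^{2a}$.
\end{proof}

\section{Regularity along strata of codimension two}

We call a chart \emph{equisingular} if it has coordinates $(x,y,w)\in\C\times\C\times\C^{n-2}$ with the following two properties. The map $\pi$ is unramified off $Y=\{x=y=0\}$. Up to a smooth positive factor,
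\begin{equation}\label{puiseux}
\mu=\prod_i|f_i|^{-2a_i},\quad f_i=y-g_i(x^{1/m},w),\quad g_i=O(x),\quad g_i-g_j=x^{k_{ij}}\cdot{\rm unit}\quad(i\ne j).
\end{equation}
Here the $g_i$ are holomorphic in $(x^{1/m},w)$ and are the roots of a reduced Weierstrass equation of $\pi^{-1}(\Supp D)$. We put $k_{ii}=\infty$. The next lemma is a standard consequence of Zariski's theory of equisingularity \cite{Zar}.

\begin{lem}\label{equi}
If $(X,D)$ is a compact klt pair, then every point outside an analytic set $Z$ of codimension at least three is the center of an equisingular chart.
\end{lem}

\begin{proof}
Outside an analytic set of codimension at least three, $X$ has quotient singularities (\cite[Propositions 9.1 and 9.3]{GKKP}, \cite[Lemma 5.8]{GK}). Take an analytic Whitney stratification compatible with this set, with $X^{\rm sing}$ and with $\Supp D$. Let $Z$ be the union of the strata of codimension at least three. Only the points of a stratum $\Sigma$ of codimension two need an argument.

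Let $w$ be a local holomorphic retraction onto $\Sigma$. By Thom's isotopy lemma, $(X,\Supp D,\Sigma)$ is topologically trivial over $\Sigma$. A chart without reflections is unramified off $\Sigma$, so the trivialization lifts to it. Thus $Y=\pi^{-1}(\Sigma)$ maps bijectively to $\Sigma$. If $\Gamma\neq1$, then $Y$ is the fixed set of $\Gamma$. In all cases $Y$ is smooth, with coordinates $w$.

If the point lies on $\Supp D$, the fibers of $w$ cut $\pi^{-1}(\Supp D)$ in reduced plane curve germs of constant topological type. Their Milnor number and multiplicity are therefore constant. For a transversal projection $x$, the order of the discriminant on each fiber is the sum of these two numbers minus one. So the discriminant is a power of $x$ times a unit, and this gives \eqref{puiseux}.
\end{proof}

Fix an equisingular chart centered on $\Supp D$. We choose weights for $x$ and $y$ by a form of Li's volume minimization \cite{Li} (compare \cite{dBS}). For $k\ge1$ put
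\[
A_i(k)=1+k-\sum_ja_j\min(k,k_{ij}).
\]
This is positive, because $\mu$ is integrable on $\{|f_i|\le|x|^k\}$, and it grows linearly in $k$. Choose $(i_0,k)$ minimizing $A_i(k)^2/k$, and set
\[
I=\{i:k_{i_0i}\ge k\},\qquad k_j=k_{i_0j},\qquad a=\sum_{j\notin I}a_jk_j,\qquad b=\sum_{i\in I}a_i,
\]
\[
A=A_{i_0}(k)=1-a+k(1-b),\qquad \gamma=\frac A{2k}.
\]
Either $k=1$, or $k$ is one of the $k_{ij}$, or $k(1-b)=1-a$. So $k$ is rational, and we enlarge $m$ so that $mk\in\mathbb Z$. If $k>1$, the left derivative at the minimum gives
\begin{equation}\label{left}
1-b\le\gamma\le(1-a)/k .
\end{equation}
The second inequality also holds if $k=1$, since then $a=0$.

The terms of $g_{i_0}$ of order less than $k$ have integral exponents. Indeed, otherwise $k>1$ and some Galois conjugate of $I$ is disjoint from $I$. This forces $a\ge b$, which contradicts \eqref{left}. After subtracting these terms from $y$, we have
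\[
g_i=x^k\big(z_i(w)+O(x^{1/m})\big)\quad(i\in I),\qquad g_j=x^{k_j}\cdot{\rm unit},\quad 1\le k_j<k\quad(j\notin I).
\]
Two of the functions $z_i$ either coincide or never meet. On the sphere with coordinate $z=y/x^k$, define
\[
\beta_Q=1-\sum_{i\in I,\ z_i=Q}a_i\quad(Q\ne\infty),\qquad\beta_\infty=\frac{1-a}k .
\]
We call $Q$ a \emph{cone point} if $\beta_Q<1$. Thus $\infty$ is a cone point exactly when $k>1$. The right derivatives of $A_i(k)^2/k$ for $i\in I$, together with \eqref{left}, give
\begin{equation}\label{troy}
\beta_Q\ge\gamma\ \text{ for all }Q,\qquad\text{while}\qquad\sum_Q(1-\beta_Q)=2-2\gamma .
\end{equation}
Hence $0<\gamma<1$, and exactly one of the following holds.
\begin{itemize}
\item[(1)] There are two cone points, and both have $\beta_Q=\gamma$.
\item[(2)] There are at least three cone points, and all have $\beta_Q>\gamma$.
\item[(3)] There are at least three cone points, and exactly one of them, $P$, has $\beta_P=\gamma$.
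\end{itemize}
Case (3) is the strictly semistable one. If $P$ is finite, it is Galois invariant by uniqueness, so $P(w)x^k$ is holomorphic, and we subtract it from $y$. Thus we may assume that $P\in\{0,\infty\}$.

Fix $K>3\max|z_i(0)|$, except in case (3) with $P=0$. In that case take $0<K<\frac13\min\{|z_i(0)|:z_i\not\equiv0\}$. So in case (3), $P$ is the only cone point on its side of the circle $|z|=K$. Put
\[
r=\max(|x|,|y/K|^{1/k}),\quad R=r^{A/2},\quad L=-\log r,\quad\rho=|x|\min_j|f_j|,\quad J=\rho\sqrt\mu .
\]
Let $S=\{x\prod f_j=0\}$. At a point off $S$, choose $i$ with $|f_i|$ minimal, and put
\[
(e_1,e_2)=\begin{cases}(x,f_i)&\text{if }|z|\le K,\\ (y,f_i)&\text{if }|z|>K\text{ and }|f_i|\le|y|/2,\\ (y,x)&\text{if }|z|>K\text{ and }|f_i|>|y|/2.\end{cases}
\]
Let $\ell=1$ in cases (1) and (2). In case (3), let $\ell=L^{-1/2}$ on whichever of $\{|z|\le K\}$ and $\{|z|>K\}$ contains $P$, and let $\ell=L^{1/2}$ on the other. The model metric is
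\begin{equation}\label{model}
h=\ell\,R^2\,|\dl e_1|^2+\frac{J^2}{\ell\,R^2}\,|\dl e_2|^2+|dw|^2 .
\end{equation}

\begin{thm}\label{local}
In an equisingular chart centered on $\Supp D$, every strictly positive weak K\"ahler-Einstein metric satisfies $\omega\approx h$ near $0$.
\end{thm}

Theorem \ref{main} follows from this, Theorem \ref{orb} and Lemma \ref{equi}. We begin with some elementary properties of the model. Whenever branches of $x^{1/m}$ matter, we work on the cover on which $x^{1/m}$ is a coordinate. This cover is unramified off $S$. Put
\[
\omega_{\log}=|\dl x|^2+\sum_j|\dl f_j|^2+|dw|^2,\qquad \tau=\rho/r^{1+k}\lesssim1 .
\]
Fix small constants $c_0,\eps>0$. For $p\notin S$ near $0$, with $i$ chosen at $p$ as above, define the \emph{box} $B_p=\{\nu_p\le1\}$, where
\[
\nu_p=c_0^{-2}\Big|\log\frac x{x(p)}\Big|^2+c_0^{-2}\Big|\log\frac{f_i}{f_i(p)}\Big|^2+\rho(p)^{-2\eps}|w-w(p)|^2 .
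\]

\begin{lem}\label{box}
{\rm (a)} On $B_p$, the functions $|x|$, $|f_j|$, $r$ and $\rho$ are comparable to their values at $p$. With $i,e_1,e_2$ chosen at $p$, we have on $B_p$
\[
\omega_{\log}\approx|\dl x|^2+|\dl f_i|^2+|dw|^2\approx|\dl e_1|^2+|\dl e_2|^2+|dw|^2 .
\]
In particular $h^n\approx\mu\,dV$.

{\rm (b)} $J\lesssim R^2\tau^{\delta_0}$ for some $\delta_0>0$.

{\rm (c)} For some $p_0>1$, the functions $t^{2(a+kb)}\mu(tx,t^ky,w)$ are bounded in $L^{p_0}$ on bounded subsets of the $(x,y)$-plane, uniformly for small $t>0$ and $w$. In particular $\int_{\{r<t\}}\mu\,dV_{x,y}\lesssim t^{2A}$.
\end{lem}

\begin{proof}
(a) Write $f_j=f_i+(g_i-g_j)$. At $p$, both summands have modulus at most $2|f_j|$. By \eqref{puiseux}, their logarithmic derivatives in the coordinates $(\log x,\log f_i,w)$ are bounded. For small $c_0$ this gives the first equivalence. It also gives the comparability statements, since $r\approx|x|+|f_{i_0}|^{1/k}$.

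If $e_1=y$, use
\[
\dl y=\frac{f_i}y\,\dl f_i+\frac{x\partial_xg_i}y\,\dl x+\frac{\partial_wg_i}y\,dw .
\]
All the coefficients are bounded. The second is bounded away from zero if $e_2=f_i$, and the first is bounded away from zero if $e_2=x$. This gives the second equivalence.

(b) Suppose first that $|z|$ is bounded, so that $|x|\approx r$. Then $|f_j|\approx r^{k_j}$ for $j\notin I$. For $j\in I$ we have $|f_j|\approx r^k$, except possibly for the indices that belong to one cone point $Q$, and these satisfy $|f_j|\gtrsim\tau r^k$. Hence $\sqrt\mu\lesssim r^{-a-kb}\tau^{\beta_Q-1}$.

If $|z|$ is large, then $|f_j|\approx|y|\approx r^k$ for $j\in I$. For $j\notin I$, distinguishing whether or not $|g_j|\ge2|y|$, we find
\[
|f_j|\gtrsim|x|^{k_j}\,r^{-k}\min_i|f_i|\gtrsim(\tau r)^{k_j}.
\]
Hence $\sqrt\mu\lesssim r^{-a-kb}\tau^{-a}$, and $a<1$ by \eqref{troy}. Since $J=\tau r^{1+k}\sqrt\mu$, this proves (b).

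(c) By (b), $\mu\lesssim r^{-2(a+kb)}\sum_j(|x||f_j|/r^{1+k})^{2\delta_0-2}$. Suppose that $p_0(1-\delta_0)<1$, and integrate first in $y$ and then in $x$. The integral of $\mu^{p_0}$ over $\{t/2<r<t\}$ is then $O(t^{2(1+k)-2p_0(a+kb)})$. Since $A>0$, the exponent is positive for $p_0$ close to $1$, and we can sum over dyadic shells.
\end{proof}

For small $\alpha>0$ let
\[
\Psi=|x|^{k\alpha}+\sum_{i\in I}|f_i|^\alpha\approx r^{k\alpha}.
\]
This function is single valued, and $\log\Psi$ is psh. The following proposition is proved in the next section.

\begin{prop}\label{models}
For all sufficiently small $\alpha,\eps>0$, there are $\delta>0$ and smooth Hermitian metrics $h_p$ on the boxes $B_p$, for $p\notin S$ near $0$, with the following properties.
\begin{itemize}
\item[\rm(i)] $h_p(p)\approx h(p)$.
\item[\rm(ii)] $h_p(q)=(1+O(\rho(p)^\delta))\,h_q(q)$ for $q\in B_p$.
\item[\rm(iii)] In cases {\rm(1)} and {\rm(2)}, the Chern curvature of $h_p$ vanishes. In case {\rm(3)} it is bounded above, in the sense of Griffiths, by
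$C\big(L^{-3/2}\,\Psi^{-1}\ddb\Psi+\rho^{-2\eps}|dw|^2\big)\otimes{\rm Id}$.
\end{itemize}
\end{prop}

In case (3) we need a bounded potential for $W=L^{-3/2}\Delta\Psi/\Psi$. Plurisubharmonicity alone gives a potential of size $\sqrt L$. The next lemma improves on this once $\omega$ is roughly known, using the fact that $Y$ has real codimension four.

\begin{lem}\label{green}
Let $\omega$ be as in Theorem \ref{local}. Suppose that $h\le\exp(CL^\vartheta)\,\omega$ near $0$, where $0<\vartheta<1$. Then on a smaller neighborhood of $0$, with $S$ removed, there is a function $v$ with
\[
\Delta v\le-W,\qquad 0\le v\le C\sum_{1\le T\le2L}T^{\vartheta-3/2},
\]
where the sum is over integers $T$.
\end{lem}

\begin{proof}
Since $h^n\approx\omega^n$, we also have $\omega\le\exp(CL^\vartheta)h$. By \eqref{model},
\begin{equation}\label{rough}
\exp(-CL^\vartheta)\le R^2\tr_\omega|\dl e_1|^2\le\exp(CL^\vartheta),\qquad|\nabla L|\le\exp(CL^\vartheta)/R .
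\end{equation}
Also $|\nabla w|\le C$, by Lemma \ref{lift}. Let $U'=\{L>j_0,\ |w|<c\}$, with $j_0$ a large integer and $c$ small.

Fix an integer $T\ge j_0$. Let $W_T$ equal $\Delta\Psi/\Psi$ on $U'\cap\{T\le L<T+1\}$ and zero elsewhere. On a smooth domain $O\Subset U'\setminus S$, solve $\Delta f=-W_T$ with zero boundary values, and extend $f\geq0$ by zero. Put $M_j=\sup_{\{L\le j\}}f$, so that $M_{j_0}=0$, and put $R_j=e^{-jA/2}$. All constants below are independent of $O$ and $T$, and $E$ denotes various quantities of the form $\exp(CT^\vartheta)$.

Let $\Psi_T=\log(\Psi+e^{-k\alpha T})$. Since $\log\Psi$ is psh,
\[
\Delta\Psi_T\ge\frac{e^{-k\alpha T}\Delta\Psi}{(\Psi+e^{-k\alpha T})^2}\gtrsim W_T .
\]
The maximum principle for $f+C\Psi_T$ on $O\cap\{L>j\}$ gives
\begin{equation}\label{lin}
\sup f\le M_j+C(T-j+1)\qquad(j_0\le j\le T).
\end{equation}
In particular $f\le CT$. We claim that
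\begin{equation}\label{decay}
M_{j+1}-M_j\le E\,R_T/R_j\qquad(j_0\le j\le T-3).
\end{equation}

The psh function $|x|^{A/2}+|y|^\gamma$ is comparable to $R$. By \eqref{rough}, its Laplacian is at least $1/(ER_j)$ on $\{L\ge j\}$. So Lemma \ref{sob}(a) gives the Poincar\'e inequality $\int\phi^2\le ER_j^2\int|\nabla\phi|^2$ for $\phi$ supported in $\bar O\cap\{L\geq j\}$.

Let $\tilde f=(f-M_j)_+$, which is supported in this set. Fix $w_0$, and let $\varphi=\exp(-|w-w_0|/(E_0R_j))$. Integration by parts gives
\[
\int|\nabla(\varphi\tilde f)|^2=\int\varphi^2\tilde fW_T+\int\tilde f^2|\nabla\varphi|^2 .
\]
Choose $E_0=\exp(CT^\vartheta)$ so large that the Poincar\'e inequality absorbs the last term. Since $\tilde f\le CT$, we get $\int\varphi^2\tilde f^2\le ER_j^2\int\varphi^2W_T$.

Next apply Lemma \ref{sob}(a) to $\Psi_T$, whose oscillation on $\{L>T-2\}$ is bounded. As test function take $\varphi$, multiplied by a cutoff in $L$ supported in $\{L>T-1\}$ and by a fixed cutoff in $w$. This is allowed by \eqref{cut}. By \eqref{rough} and Lemma \ref{box}(c),
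\[
\int\varphi^2W_T\le\frac E{R_T^2}\int_{\{L>T-1\}}\varphi^2\le ER_T^2R_j^{2n-4}.
\]
Therefore $R_j^{-2n}\int\varphi^2\tilde f^2\le E(R_T/R_j)^2$.

The function $\tilde f$ is subharmonic on $\{j-1<L<j+2,\ |w-w_0|<R_j\}\setminus S$, and $\varphi\approx1$ there. On this set consider the metric $R_j^{-2}\omega$ in the coordinates $(e^jx,e^{jk}y,(w-w_0)/R_j)$. Its volume density is uniformly bounded in $L^{p_0}$, by Lemma \ref{box}(c). Cutoff functions in $L$ and $w$ have gradient at most $E$, by \eqref{rough}. So \eqref{moser} gives $\tilde f\le ER_T/R_j$ on $\{j\le L\le j+1,\ w=w_0\}$. As $w_0$ is arbitrary, \eqref{decay} follows.

Summing \eqref{decay} gives $M_j\le Ee^{-A(T-j)/2}$ for $j\le T-2$. Hence $f\le Ce^{-cT}$ on $\{L\le T/2\}$. Taking $T-j$ to be a large multiple of $T^\vartheta$ in \eqref{lin}, we also get $f\le CT^\vartheta$ everywhere.

As $O$ exhausts $U'\setminus S$, the functions $f$ increase to a solution $v_T$ of $\Delta v_T=-W_T$ with the same two bounds. The function $v=\sum_TT^{-3/2}v_T$ has the required properties.
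\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{lift}, $\omega\ge c\,\omega_E$ and ${\rm Ric}(\omega)\ge-C\omega$. Since $h^n\approx\omega^n$, it is enough to bound $\tr_\omega h$ from above. Choose $\eps$ so small that $\rho^{-2\eps}\in L^{2q_0}(\omega^n)$.

We glue the local models by Richberg's maximum construction. Choose a locally finite family of boxes such that the smaller sets $\{\nu_p<1/4\}$ cover the complement of $S$ near $0$. Put
\[
G_p=\log\tr_\omega h_p-C_1\rho(p)^\delta\nu_p,\qquad G(q)=\max_{B_p\ni q}G_p(q).
\]
After decreasing $\delta$, the numbers $\rho(p)^\delta$ for two intersecting boxes differ by a factor of at most two. By (ii), if $C_1$ is large, the maximum is never attained by a box with $\nu_p(q)>3/4$. So $G$ is locally a maximum of finitely many smooth functions. By (i) and (ii), $G=\log\tr_\omega h+O(1)$. Taking also the maximum over the branches of $x^{1/m}$, we regard $G$ as a function on $U\setminus S$.

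If the curvature of $h_p$ is at most $\Theta\otimes{\rm Id}$, the Chern-Lu inequality reads $\Delta\log\tr_\omega h_p\ge-C-\tr_\omega\Theta$. It does not require $h_p$ to be K\"ahler. The bounded psh function $\Phi=|x|^\delta+\sum_j|f_j|^\delta$ satisfies
\[
\rho(p)^\delta\,\ddb\nu_p\lesssim\ddb\Phi+\rho^{-2\eps}|dw|^2\quad\text{on }B_p .
\]
Hence (iii) gives
\begin{equation}\label{final}
\Delta(G+C\Phi)\ge-C\rho^{-2\eps}-CW,
\end{equation}
where the last term occurs only in case (3).

Since $\omega\ge c\,\omega_E$, we have $G\le C(1-\log\rho)$. Near a point of $\{x=0\}\setminus Y$, the metric $h$ is equivalent to $\omega_E$. Near a point of $\{f_i=0\}\setminus Y$, it is equivalent to $\omega_E+|f_i|^{-2a_i}|df_i|^2$. By Lemma \ref{lift}, $G$ is therefore locally bounded above off $Y$. In cases (1) and (2), Lemma \ref{max} now finishes the proof.

In case (3), suppose that $v\ge0$ and $\Delta v\le-W$. By \eqref{final}, Lemma \ref{max} applies to $G+C\Phi-Cv$ and gives $G\le C+Cv$ near $0$. We use this three times. First, since $\log\Psi$ is psh,
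\[
\Delta\sqrt{-\log\Psi}\le-\tfrac14(-\log\Psi)^{-3/2}\,\Delta\Psi/\Psi .
\]
Thus $G\le C\sqrt L$. Next, Lemma \ref{green} with $\vartheta=1/2$ gives $G\le C\log L$. Finally, Lemma \ref{green} now applies with $\vartheta=1/4$ and gives a bounded $v$. So $G$ is bounded above.
\end{proof}

\section{Almost flat local models}

It remains to prove Proposition \ref{models}. We first fix $w$ and replace the branches of $D$ by their leading terms. Let $h_w$ be the metric on the $(x,y)$-plane given by the first two terms of \eqref{model}, formed with the functions $y-z_i(w)x^k$, $i\in I$, in place of the $f_j$, and with
\[
\mu_w=|x|^{-2a}\prod_{i\in I}|y-z_i(w)x^k|^{-2a_i}
\]
in place of $\mu$. Up to a constant, $\mu_w$ is the density of $\Upsilon_w\wedge\bar\Upsilon_w$, where
\[
\Upsilon_w=x^{A/2}\,d(x^{A/2})\wedge\prod_{Q\ne\infty}(z-Q)^{\beta_Q-1}dz .
\]
Multivalued expressions such as this one are defined up to constant factors of modulus one, and these do not affect the metrics below.

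Let $\mathsf d$ be the spherical distance from $z$ to the set of cone points. Near a cone point $Q$ we use the coordinate $\zeta=z-Q$, or $\zeta=1/z$ if $Q=\infty$. Put $s_Q=x^{A/2}$ if $|Q|<K$, and $s_Q=y^\gamma$ otherwise. Let $\eta_Q$ be the multiple of $d\zeta$ with $ds_Q\wedge\eta_Q=\Upsilon_w$. Then near $Q$
\[
|s_Q|\approx R,\qquad \eta_Q=s_Q\,\zeta^{\beta_Q-1}\cdot{\rm unit}(\zeta)\,d\zeta .
\]
Let $h_w^0$ denote $h_w$ with $\ell$ replaced by $1$. It is homogeneous of degree $A$ under $(x,y)\mapsto(tx,t^ky)$, and near $Q$
\begin{equation}\label{hom}
h_w^0\approx|ds_Q|^2+|\eta_Q|^2 .
\end{equation}

\begin{lem}\label{cone}
There are $\alpha>0$ and Hermitian metrics $H_w$, defined for $\mathsf d>0$ and small $r$, with the following properties. Statements {\rm(b)} and {\rm(c)} are asserted where the error terms are small.
\begin{itemize}
\item[\rm(a)] $H_w\approx h_w$.
\item[\rm(b)] $H_{w'}=\big(1+O((L/\mathsf d)^C|w-w'|^\alpha)\big)H_w$.
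\item[\rm(c)] Near a cone point $Q$,
\[
H_w=\big(1+O(L^C\mathsf d^\alpha)\big)\big(\kappa|ds_Q|^2+\kappa^{-1}|\eta_Q|^2\big),
\]
where $\kappa=\kappa_{Q,w}\approx\ell$. In cases {\rm(1)} and {\rm(2)}, $\kappa$ is constant. In case {\rm(3)}, it is a constant times $(c_Q-c\log|s_Q|^2)^{\pm1/2}$. All these constants are H\"older continuous in $w$.
\item[\rm(d)] In cases {\rm(1)} and {\rm(2)}, $H_w$ is flat. In case {\rm(3)}, its curvature is bounded by
\[
CL^{-3/2}\big(r^{-2}|dx|^2+r^{-2k}|dy|^2+\mathsf d^\alpha|\dl\zeta|^2\big),
\]
where the last term occurs only near the cone points.
\end{itemize}
\end{lem}

\begin{proof}[Proof in cases {\rm(1)} and {\rm(2)}]
We use Panov's flat cones \cite{Pan}, as in \cite{dBS}. Consider the equation
\begin{equation}\label{liou}
\varphi_{z\bar z}=e^{-2\varphi}\prod_{Q\ne\infty}|z-Q|^{2\beta_Q-2},\qquad\varphi-\gamma\log(1+|z|^2)\ \text{bounded}.
\end{equation}
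It says that $\varphi_{z\bar z}|dz|^2$ has curvature $4$ and cone angles $2\pi\beta_Q$. In case (1), a solution is $\log(|z-Q_1|^{2\gamma}+|z-Q_2|^{2\gamma})$ plus a constant, with $1$ in place of $|z-Q_2|$ if $Q_2=\infty$. In case (2), a solution exists by Troyanov's theorem \cite{Tro}, whose hypothesis is $0<2-\sum(1-\beta_Q)<2\min\beta_Q$.

We claim that $\varphi-\gamma\log(1+|z|^2)$ can be chosen to depend H\"older continuously on $w$, with values in $C^0(\PP^1)$. In case (1) this is clear. In case (2), write \eqref{liou} on the round sphere. Its singular coefficient is a H\"older function of $w$ with values in $L^{p_0}$, for $p_0$ close to $1$. The linearization $W^{2,p_0}\to L^{p_0}$ is Fredholm of index zero. By the implicit function theorem it suffices to show that it is injective. This is known (see \cite{LuoTian}), and we recall the reason.

An element $v$ of the kernel is a bounded eigenfunction of the spherical metric with eigenvalue $8$. We have $|v_{\zeta\bar\zeta}|\lesssim|\zeta|^{2\beta_Q-2}$, so the Newton potential gives
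\begin{equation}\label{newton}
|v_\zeta|\lesssim|\zeta|^{\beta_Q-1+\alpha}\qquad\text{for }\alpha<\min(\beta_Q,1-\beta_Q).
\end{equation}
Thus the spherical gradient of $v$ tends to zero at the cone points. By Bochner's formula, the Laplacian of $|\nabla v|^2+4v^2$ is twice the squared norm of the trace-free Hessian of $v$. A bounded subharmonic function on a punctured sphere is constant. So $\nabla^{1,0}v$ is a holomorphic vector field. It has at least three zeros, and hence $v=0$. This proves the claim.

Put $H_w=\ddb(|x|^Ae^\varphi)$. By Liouville's formula, $e^\varphi$ is locally $|u_1|^2+|u_2|^2$ with $u_1,u_2$ holomorphic. So $H_w$ is flat. Statement (b) follows from the claim and from interior estimates for \eqref{liou} on discs of radius comparable to $\mathsf d$.

Near $Q$, write the potential as $|s_Q|^2e^{\varphi_Q(\zeta)}$. Then
\[
H_w=e^{\varphi_Q}|ds_Q+s_Q\partial\varphi_Q|^2+e^{-\varphi_Q}|\eta_Q|^2 .
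\]
The function $\varphi_Q$ also satisfies \eqref{newton}. This gives (c), with $\kappa=e^{\varphi_Q(0)}$ and with error $O(\mathsf d^\alpha)$. Statement (a) follows from \eqref{hom} and homogeneity.
\end{proof}

\begin{proof}[Proof in case {\rm(3)}]
Here \eqref{liou} has no solution, and we use a harmonic section of a flat line bundle instead. Put $(s,t)=(x^{A/2},z)$ if $P=\infty$, and $(s,t)=(y^\gamma,1/z)$ if $P=0$. Then $P$ is the point $t=\infty$. We have $s=s_Q$ for every cone point $Q\ne P$, and $s=s_Pt^{-\gamma}$.

Let $t_1,\dots,t_l$ be the other cone points, with angles $2\pi\beta_1,\dots,2\pi\beta_l$. Then $l\ge2$ and $\sum(1-\beta_j)=1-\gamma$. Moreover
\[
\Upsilon_w=s\,ds\wedge\Pi(t)\,dt,\qquad\Pi=c_1(w)\prod_j(t-t_j)^{\beta_j-1},\qquad c_1\neq0 .
\]

\emph{Step 1: a harmonic section.} Cut the $t$-plane along disjoint arcs from the points $t_j$ to $\infty$. For a polynomial $\mathsf q$ of degree at most $l-2$, let
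\[
N(t)=\int_{t_1}^t\mathsf q(t')\prod_j(t'-t_j)^{-\beta_j}\,dt' .
\]
The integrand is $O(|t'|^{-1-\gamma})$ at infinity, so $N$ is bounded.

The map $\mathsf q\mapsto(N(t_2),\dots,N(t_l))$ is injective. Indeed, if $N$ vanishes at every $t_j$, then across each cut it is multiplied by a constant of modulus one. So $|N|$ is a bounded subharmonic function on $\C$, and $N=0$. By a dimension count the map is bijective. Hence there is a unique $\mathsf q$ for which
\[
M(t)=\int_{t_1}^t\Pi\,dt'+\overline{N(t)}
\]
vanishes at every $t_j$. The periods involved are holomorphic in $w$, so $\mathsf q$ depends smoothly on $w$.

The function $M$ has the same multiplicative monodromy as $\Pi$. Also $\mathsf q\ne0$. Otherwise $M/\Pi$ would be a nonzero entire function of linear growth with $l\ge2$ zeros. Termwise integration gives
\begin{equation}\label{M}
M=O(\mathsf d^\alpha)\ \text{ near }t_j,\qquad M=\frac{c_1}\gamma t^\gamma+O(|t|^{\gamma-1}+|t|^{-\gamma})\ \text{ near }\infty .
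\end{equation}
There is no constant term at $\infty$, because the monodromy $e^{2\pi\sqrt{-1}\gamma}$ there is nontrivial.

\emph{Step 2: the metric.} Let $dA$ be Lebesgue measure on $\C$. Define $c>0$ by $c\gamma=\frac2\pi\int|N'|^2dA$, and put
\[
\Lambda=-c\log|s|^2-\frac2\pi\int\log|t-t'|^2\,|N'(t')|^2\,dA(t').
\]
Then $\Lambda=-c\log R^2+O(1)\approx L$, and $\ddb\Lambda=-2|dN|^2$. Near any cone point $Q$, including $P$, the function $\Lambda+c\log|s_Q|^2$ depends only on $\zeta$. The power bounds on $N'$ give
\begin{equation}\label{Lam}
\begin{gathered}
\Lambda=c_Q-c\log|s_Q|^2+O(\mathsf d^\alpha),\qquad
\partial\Lambda=-c\,\dl s_Q+O(\mathsf d^\alpha)\,\dl\zeta,\\
dN=O(\mathsf d^\alpha)\,\dl\zeta .
\end{gathered}
\end{equation}
Define
\[
H_w=\Lambda^{1/2}|\theta_1|^2+\Lambda^{-1/2}|\theta_2|^2,\qquad\theta_1=ds,\qquad\theta_2=s\Pi\,dt+M\,ds .
\]
This metric is single valued, and $\theta_1\wedge\theta_2=\Upsilon_w$.

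Near $Q\ne P$ we have $\theta_1=ds_Q$ and $\theta_2=\eta_Q+O(\mathsf d^\alpha)ds_Q$. Near $P$, substitute $s=s_Pt^{-\gamma}$ and use \eqref{M}. Up to factors of modulus one, and up to errors of $h^0_w$-norm $O(\mathsf d^\alpha)$, we get $\theta_2=(c_1/\gamma)ds_P$ and $\theta_1=(\gamma/c_1)\eta_P$. Together with \eqref{Lam}, this proves (c).

By homogeneity it also gives $|\theta_1|^2+|\theta_2|^2\approx h_w^0$. Hence
\[
H_w\approx L^{1/2}|ds|^2+L^{-1/2}h^0_w .
\]
On the side of the circle $|z|=K$ that contains $P$, the form $|ds|^2$ is comparable to the second term of $h_w^0$. On the other side it is comparable to the first term. This proves (a).

The density of $|dN|^2$ is a H\"older function of $w$ with values in $L^{p_0}(\PP^1)$. The $w$-derivatives of $M$ and $\Pi$ are $O(\mathsf d^{-C})$. This proves (b), and the H\"older continuity of the constants in (c).

\emph{Step 3: the curvature.} Near a given point, write $M=N_1+\bar N$ with $N_1'=\Pi$, and change the additive constants so that $N$ vanishes at the point. Then $\theta_2=d(sN_1)+\bar N\,ds$. Put $\psi=\frac12\log\Lambda$. In the holomorphic coframe $(ds,d(sN_1))$,
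\[
|v|^2_{H_w}=e^\psi|v_1|^2+e^{-\psi}|v_2+\bar Nv_1|^2 .
\]
Differentiating this twice, we find that the curvature at the point, evaluated on $v$ in the direction $\xi$, equals
\[
\big(\psi_{\xi\bar\xi}+e^{-2\psi}|N_\xi|^2\big)\big(e^{-\psi}|v_2|^2-e^\psi|v_1|^2\big)+4e^{-\psi}\,{\rm Re}\big(v_2\bar v_1N_\xi\psi_{\bar\xi}\big).
\]
Since $\Lambda_{\xi\bar\xi}=-2|N_\xi|^2$, the terms of order $\Lambda^{-1}$ cancel:
\[
\psi_{\xi\bar\xi}+e^{-2\psi}|N_\xi|^2=-\frac{|\Lambda_\xi|^2}{2\Lambda^2}.
\]
So the curvature is bounded by $C\Lambda^{-3/2}(|\partial\Lambda|^2+|dN|^2)$. Now (d) follows from \eqref{Lam}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{models}]
Fix $\sigma>0$ very small compared with $\eps\alpha$, $1/m$ and $A$. Call $p$ \emph{thick} if $\mathsf d\ge r^\sigma$ at $p$, where the cone points are those of the parameter $w(p)$. Otherwise call $p$ \emph{thin}. Below, $\delta>0$ may decrease from line to line. Since $\rho\le r$, powers of $L$ are absorbed by $\rho^\delta$.

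\emph{Definition of $h_p$.} If $p$ is thick, put
\[
h_p=H_{w(p)}+|dw|^2 .
\]
On $B_p$ we then have $\mathsf d\approx\mathsf d(p)$, by Lemma \ref{box}(a), and
\begin{equation}\label{thick}
\frac{f_i}{y-z_i(w(p))x^k}=1+O\Big(\frac{r^{1/m}+\rho^\eps}{\mathsf d}\Big)\quad(i\in I),\qquad
-\frac{f_j}{g_j}=1+O\Big(\frac{r^{1/m}}{\mathsf d}\Big)\quad(j\notin I).
\end{equation}
For $i\in I$, differentiation gives
\begin{equation}\label{thick2}
\dl f_i=\dl\big(y-z_i(w(p))x^k\big)+O(r^\delta)+O(1/\mathsf d)\,dw,
\end{equation}
where the first error is measured by $\omega_{\log}$. By \eqref{thick}, there is a unit $u_0(w)$ such that the $n$-form
\[
\Upsilon=u_0(w)\prod_jf_j^{-a_j}\,dx\wedge dy\wedge dw
\]
has modulus $(1+O(r^\delta))\,|\Upsilon_{w(p)}\wedge dw|$ on every thick box. In wedge products, $dw$ stands for $dw_1\wedge\dots\wedge dw_{n-2}$.

If $p$ is thin, then $z(p)$ is close to a unique cone point $Q$, and $s_Q$ is a power of $e_1$. Let $\eta_p$ be the holomorphic multiple of $de_2$ on $B_p$ with $ds_Q\wedge\eta_p\wedge dw=\Upsilon$. By Lemma \ref{box}(a), $|\eta_p|^2\approx(J/R)^2|\dl e_2|^2$. Put
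\[
h_p=\kappa|ds_Q|^2+\kappa^{-1}|\eta_p|^2+|dw|^2,\qquad\kappa=\kappa_{Q,w(p)} .
\]

\emph{Proof of {\rm(i)}.} At thin points this is immediate. At thick points it follows from Lemma \ref{cone}(a), \eqref{thick} and \eqref{thick2}. Indeed, since $J\lesssim R^2$, the two errors in \eqref{thick2} contribute at most $CLr^{2\delta}h$ and $CL^{1/2}R^2\mathsf d^{-2}|dw|^2$ to \eqref{model}. Both are $o(1)h$.

\emph{Proof of {\rm(ii)}.} If $p$ and $q$ are both thick, use Lemma \ref{cone}(b) with $|w(p)-w(q)|\le\rho(p)^\eps$.

If one of them is thin, then $\tau\lesssim r^{\sigma/k}$ on $B_p$. Since $\rho=\tau r^{1+k}$, this gives $\rho\gtrsim\tau^C$. By Lemma \ref{box}(b),
\begin{equation}\label{small}
J/R^2\lesssim\rho^\delta .
\end{equation}

Suppose that both points are thin. At $q$, the forms $\eta_p$ and $\eta_q$ have the same wedge product with $ds_Q\wedge dw$, and both have $\omega_{\log}$-norm $O(J/R)$. So their difference is a combination of $\dl e_1$ and $dw_1,\dots,dw_{n-2}$ with coefficients $O(J/R)$. By \eqref{small}, the difference has norm $O(\rho^\delta)$ with respect to $|ds_Q|^2+|dw|^2$. The two values of $\kappa$ have ratio $1+O(\rho^\delta)$. This gives (ii) for such pairs.

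Suppose that exactly one of the points is thin. Then $\mathsf d\approx r^\sigma$ and $\rho\gtrsim r^C$, so errors of size $r^\delta$ are acceptable. By Lemma \ref{cone}(c), the thick model agrees with $\kappa|ds_Q|^2+\kappa^{-1}|\eta_Q|^2+|dw|^2$ up to such an error. Let $\eta$ be the form used in the thin model. By \eqref{thick} and \eqref{thick2},
\[
\eta_Q=c'\eta+O(J/R)\,\dl e_1+O(R/\mathsf d)\,dw,\qquad|c'|=1+O(r^\delta).
\]
Now (ii) follows from \eqref{small} as before.

\emph{Proof of {\rm(iii)}.} In cases (1) and (2), the thick models are flat by Lemma \ref{cone}(d). The thin models are flat because they have holomorphic unitary coframes.

In case (3), a thin model is diagonal in a holomorphic coframe. Its curvature is bounded by $CL^{-2}|\dl e_1|^2$, and hence by the first two terms in Lemma \ref{cone}(d). So it remains to bound the three terms in that estimate, the last one only on thick boxes. We have
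\[
\frac{\ddb\Psi}\Psi\approx\Big(\frac{|x|}r\Big)^{k\alpha}|\dl x|^2+\sum_{i\in I}\Big(\frac{|f_i|}{r^k}\Big)^\alpha|\dl f_i|^2 .
\]
Take $k\alpha\le2$, and write $dy=df_i+dg_i$ with $i\in I$. This gives
\[
r^{-2}|dx|^2+r^{-2k}|dy|^2\lesssim\Psi^{-1}\ddb\Psi+|dw|^2 .
\]
Near $Q=\infty$, we have $\mathsf d\approx(|x|/r)^k$ and $\dl\zeta=k\,\dl x-\dl y$. On a thick box near $Q=z_i$, we have $\mathsf d\approx|f_i|/r^k$ and $|x|\approx r$, and \eqref{thick2} gives
\[
|\dl\zeta|^2\lesssim|\dl f_i|^2+|\dl x|^2+\mathsf d^{-2}|dw|^2 .
\]
In both cases
\[
\mathsf d^\alpha|\dl\zeta|^2\lesssim\Psi^{-1}\ddb\Psi+r^{-2\sigma}|dw|^2 .
\]
Since $r^{-2\sigma}\le\rho^{-2\eps}$, this proves (iii).
\end{proof}

\end{document}
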